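# Fractal percolation has an intrinsic metric

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in every dimension and for all retention probabilities close to 1, the number of steps of size $N^{-n}$ needed to travel inside the fractal percolation set, multiplied by $N^{-nD}$ for a suitable $D>1$, converges almost surely to a geodesic metric on the connected components.

## 1. Introduction

Mandelbrot's fractal percolation [Man] is built as follows. Given integers $d,N\ge2$ and $0<p<1$, cut $Q_0=[0,1]^d$ into $N^d$ congruent cubes, keep each of them independently with probability $p$, and treat every kept cube in the same way. The points that are never removed form a random compact set $E$. Precise definitions are in Section 3, and [KT] is a recent survey.

Chayes, Chayes and Durrett [CCD] proved that, for large $p$, a component of $E$ joins opposite faces of $Q_0$ with positive probability. In the plane, Meester [Me] showed that the crossing can be realised by an arc. Broman, Camia, Joosten and Meester [BCJM] showed that the non-trivial planar components are unions of Hölder curves.

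These curves are necessarily rough. Chayes [C] proved that a planar crossing meets at least $N^{(1+\varepsilon)n}$ grid squares of side $N^{-n}$, and Orzechowski [O] gave an explicit $\varepsilon$. Buczolich, Järvenpää, Järvenpää, Keleti and Pöyhtäri [BJJKP] proved in every dimension that $E$ is purely $\alpha$-unrectifiable for $\alpha$ close to 1. They did so by showing that broken line approximations of a curve staying near $E$ gain length at an exponential rate. See [GGJ] for related results on directed paths.

So Euclidean length cannot measure distances in $E$, and one wants to know what replaces it. Let $T_n(x,y)$ be the least number of continua in $E$, each of diameter at most $N^{-n}$, that form a chain from $x$ to $y$. This is the tortuosity of [AB], minimised over all connections. The results above bound the exponential growth rate of such quantities.

Our main theorem (Theorem 6.3) gives their exact asymptotics. For all $d,N\ge2$ and all $p<1$ close enough to 1, there is $D>1$ such that, almost surely,
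$$N^{-nD}\,T_n(x,y)\longrightarrow\rho(x,y)$$
uniformly over all pairs $x,y$ in a common component of $E$. On each component, $\rho$ is a geodesic metric inducing the Euclidean topology. No subsequence and no correction to the power $N^{nD}$ is needed. In particular, the shortest crossing of the cube has a positive and finite renormalised length (Corollary 6.4). To our knowledge, no such limit was known for any $p<1$.

Limits of this kind are known on hierarchical graphs [KKT] and for Liouville quantum gravity [DDDF, GM, DG]. Geodesic metrics have also been constructed for conformal loop ensembles [Mi, MT, MY] and for planar critical percolation [DMMY]. We borrow several ideas from this literature.

- The plan of improving optimal bi-Lipschitz constants is due to Gwynne and Miller [GM].
- The counting argument follows Ding and Gwynne [DG] and, ultimately, van den Berg and Kesten [BK].
- Devlin [De] obtained almost sure convergence for Liouville quantum gravity by comparing cutoffs.
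- Our good cubes are those of [CCD, DM].

We have neither planarity nor a continuous field to perturb, and the holes of $E$ cannot be crossed. Planar circuits are replaced by subsets of $E$ that no large continuum can avoid. Perturbations of a field are replaced by thin tubes, which attract geodesics precisely because $E$ is unrectifiable. The restriction to large $p$ is used in an essential way; see Question 6.5.

Section 2 explains the proof and Section 3 fixes notation. Section 4 studies good cubes, Section 5 shows that $T_n$ has order $N^{nD}$, and Section 6 proves the main theorem. Estimates for lattice animals and the proofs of two key propositions are placed in three appendices.

## 2. Idea of the proof

For $p$ near 1, most cubes contain a connected subset of $E$, the *core*, which meets every large continuum passing through the cube. Two paths that come close to each other can therefore be joined through cores. Together with concentration of measure, this shows that the cheapest way of crossing a cube and the diameter of its core have the same order. This order is multiplicative up to constants, so it equals $\lambda^n$ for some $\lambda$. Unrectifiability gives $\lambda>N$.

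Put $\rho_n=\lambda^{-n}T_n$. Cutting a geodesic into small pieces shows that an approximate inequality $\rho_{n'}\le\kappa\rho_n$ is inherited by $\rho_{n'+k}$ and $\rho_{n+k}$, with almost no loss in $\kappa$. Hence any two fine resolutions are bi-Lipschitz equivalent, and both optimal constants are at least 1.

Suppose that their product exceeds 1. Then, across a long straight row of small cubes, one of the two inequalities is far from sharp with probability bounded below. Take a small cube visited by a geodesic and replace its contents by a very thin tube containing such a row. Since $\lambda>N$, the tube is a shortcut, so the new geodesic uses it. The replacement has bounded probabilistic cost. It follows that geodesics spend a fixed proportion of their length in such rows, which improves an optimal constant. This contradiction shows that both constants equal 1.

## 3. Fractal percolation model

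Distances and diameters in $\mathbb R^d$ are taken in the maximum norm, and $B(x,r)$ is the closed ball. We write $\|\cdot\|_s$ for the $L^s$ norm of a random variable, and set
$$\mathbf B=[-10,10]^d,\qquad a=10^4d^2,\qquad b=200d,\qquad \eta=1/(100d).$$

Let $\mathcal Q_n$ be the family of closed cubes of side $N^{-n}$ in the standard grid of the whole of $\mathbb R^d$. These cubes have *level* $n$. Every cube of positive level is *chosen* with probability $p$, independently. The *configuration in $Q$* consists of the states of the proper subcubes of $Q$. A subcube $R$ is *open in $Q$* if all cubes $R'$ with $R\subset R'\subsetneq Q$ are chosen.

Let $E_Q$ be the set of points that lie, at every level, in a cube open in $Q$. Then $E=E_{Q_0}$, and the sets $E_Q$, $Q\in\mathcal Q_k$, are independent scaled copies of $E$. For $U\subset\mathcal Q_k$ put $E_U=\bigcup_{Q\in U}E_Q$. For $j\ge k$, let $U_j$ be the family of level $j$ cubes that are open in a member of $U$. Thus $E_U=E_{U_j}$. We discard the null event that some $E_Q$ contains a vertex of a grid cube.

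Write $\mathcal B_r(Q)$ for the $(2r+1)^d$ cubes of the level of $Q$ centred at $Q$. Two cubes of one level are *adjacent* if they share more than one point. An *animal* is a finite family of cubes of one level whose union is connected.

**Definition 3.1.** An *$n$-chain* in $F$ from $x$ to $y$ consists of points $x=x_0,\dots,x_s=y$ and continua $K_1,\dots,K_s\subset F$, the *links*, such that $x_{i-1},x_i\in K_i$ and $\operatorname{diam}K_i\le N^{-n}$. When speaking of diameters and intersections, we identify a chain with its union. Let $T_n^U(x,y)$ be the least number of links of an $n$-chain in $E_U$ from $x$ to $y$. A minimising chain is a *geodesic*. We write $T_n$ when $U=\{Q_0\}$.

The functions $T_n^U$ satisfy the triangle inequality. All events below are obtained from Borel events by projections and countable operations, so they are measurable in the completed probability space.

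**Lemma 3.2.**

(a) If a continuum $K$ contains $x$ and a point at distance at least $r$ from $x$, then $K\cap B(x,r)$ contains a continuum through $x$ of diameter at least $r$.

(b) Let $V\subset\mathcal Q_k$ cover a continuum $K$ that contains no vertex of level $k$. Then the cubes of $V$ meeting $K$ form a family that is connected under adjacency.

(c) If a finite union of compact sets $A_i\subset E_U$ is connected, its $T^U_n$-diameter is at most the sum of the $T_n^U$-diameters of the $A_i$.

(d) Let $F,F'$ be compact. Suppose that a chain in $F\cup F'$ starts outside $F'$ and that $K_i$ is its first link meeting $F'$. After $K_i$ is replaced by a subcontinuum, $K_1,\dots,K_i$ is a chain in $F$ ending in $F\cap F'$. We call this *stopping* the chain at $F'$.

*Proof.* Claims (a) and (d) follow from the boundary bumping theorem: every component of a closed proper subset of a continuum meets the relative boundary of that subset. Claims (b) and (c) hold because a finite closed cover of a connected set has a connected intersection graph. ∎

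The letters $c,C$ denote positive constants that may change from line to line. In Section 4 and in Appendices A and B they depend only on $d$. Elsewhere they may depend on all fixed parameters, but never on levels or resolutions.

## 4. Good cubes and their cores

Let $M=N^m$, where the large integer $m$ will be fixed in Proposition 5.1. The *cells* of $Q\in\mathcal Q_k$ are its subcubes of level $k+m$. Call $Q$ *full* if all its subcubes of levels $k+1,\dots,k+m$ are chosen.

**Definition 4.1.** Every cube is $0$-good. A cube is $(i+1)$-good if it is full and at most one of its cells is not $i$-good. A cube is *good* if it is $i$-good for all $i$, and *bad* otherwise.

A cube is good exactly when it is full and has at most one bad cell. The probabilities $\beta_i$ of not being $i$-good satisfy $\beta_{i+1}\le 2M^d(1-p)+M^{2d}\beta_i^2$. Hence, for fixed $m$, the probability $\beta$ of being bad tends to $0$ as $p\to1$.

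For good $Q$, set $\Gamma^{(0)}_Q=Q$ and $\Gamma_Q^{(i+1)}=\bigcup_R\Gamma_R^{(i)}$, where $R$ runs over the good cells of $Q$. The *core* of $Q$ is $\Gamma_Q=\bigcap_i\Gamma_Q^{(i)}$. It lies in $E_Q$ and is the union of the cores of the good cells.

**Lemma 4.2.** Let $M$ be large in terms of $d$.

(a) A core is a continuum that meets every edge of its cube. Cores of adjacent good cubes intersect.

(b) If a continuum of diameter at least $N^{-k}$ is covered by good cubes of level $k$, it meets the core of one of them.

*Proof.* (a) Adjacent good cubes share an edge. Among the $M$ pairs of cells along this edge, at least $M-2$ consist of two good cells. Iterating, we obtain nested pairs that shrink to a common point of the cores. The same argument works along any edge of a single cube. The good cells of $Q$ are connected under adjacency, since $d\ge2$. By induction, every $\Gamma_Q^{(i)}$ is connected, and so is their intersection.

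(b) Rescale so that cells have side 1, and take a point $z$ of the continuum $K$. The ball $B(z,M/3)$ meets at most $2^d$ bad cells of the covering cubes. The function $|\cdot-z|$ takes on $K$ all values in $[0,M/3]$. Hence, for large $M$, there is $z'\in K$ such that $B(z',1)$ avoids all those bad cells. By Lemma 3.2(a), $K$ has a subcontinuum of diameter at least 1 that is covered by good cells. Iterating gives nested subcontinua, and any common point of them lies in a core. ∎

For good $Q$, let $Y_n(Q)$ be the $T_n^{\{Q\}}$-diameter of $\Gamma_Q$. For bad $Q$, put $Y_n(Q)=0$. The core of a cube of level at least $n$ is a single link, so $Y_n(Q)<\infty$.

The next lemma says that passing through a cube for free gains little if the cubes around it are good.

**Lemma 4.3.** Let $V\subset\mathcal Q_l$ and $R_1,\dots,R_t\in V$. Assume that all cubes of $V'=V\cap\bigcup_i\mathcal B_3(R_i)$ are good, and that the following hold.

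- For each $i$, the cubes $R_i$ and $R_{i+1}$ are adjacent or are joined by an $n$-chain in $E_V$.
- The point $x$ lies in $\Gamma_{R_1}$, or it is at distance at least $2N^{-l}$ from $R_1$ and is joined to $R_1$ by such a chain.
- The same holds for $y$ and $R_t$.

If these chains have $s$ links in total, then
$$T_n^V(x,y)\le s+\sum_{R\in V'}Y_n(R).$$

*Proof.* Let $\Sigma$ be the union of all the links and of the cores of the cubes in $V'$. Let $K$ be one of the chains, and suppose that it meets $R_i$.

If $\operatorname{diam}K\ge2N^{-l}$, then $K$ has a subcontinuum of diameter at least $N^{-l}$ that meets $R_i$ and stays within distance $N^{-l}$ of it. The cubes of $V$ meeting this subcontinuum belong to $V'$ and are connected under adjacency. By Lemma 4.2, $K$ and $\Gamma_{R_i}$ lie in one component of $\Sigma$.

If $\operatorname{diam}K<2N^{-l}$, all cubes of $V$ meeting $K$ belong to $V'$, and their cores form a connected set.

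Thus $x$, $y$ and all the $\Gamma_{R_i}$ lie in one component of $\Sigma$. Apply Lemma 3.2(c). ∎

A point $z$ is *regular at level $l$* if all cubes of $\mathcal B_4(Q_l(z))$ are good. Here $Q_l(z)$ is the level $l$ cube whose half-open version contains $z$. *Step $i$* means level $im$.

**Lemma 4.4.** Fix $m$, and let $p$ be close enough to 1. For every $i\ge8d/\eta$, the following holds with probability at least $1-M^{-ai}$: any two points of $\mathbf B$ are regular at a common step in $[i,(1+\eta)i]$.

*Proof.* Fix $z,z'$ and put $\mathcal A_j=\mathcal B_4(Q_{jm}(z))\cup\mathcal B_4(Q_{jm}(z'))$. Let $D_j$ be the event that some cube of $\mathcal A_j$ is not full or has a bad cell outside $\mathcal A_{j+1}$. These events depend on the states of disjoint sets of cubes, and $\mathbb P(D_j)\le CM^d\beta$.

If $D_j$ fails, then $\mathcal A_{j+1}$ contains at least twice as many bad cubes as $\mathcal A_j$. Since $\#\mathcal A_j<2^{4d}$, a bad cube in $\mathcal A_j$ forces one of $D_j,\dots,D_{j+4d-1}$ to occur. So $z$ and $z'$ have no common regular step in $[i,(1+\eta)i]$ with probability at most $(CM^d\beta)^{\eta i/(8d)}$. There are at most $CM^{4di}$ pairs to consider, and the claim follows for small $\beta$. ∎

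For $U\subset\mathcal Q_0$, let $\Gamma^i$ be the union of the cores of the good cubes in $U_{im}$. Then $\Gamma^i\subset\Gamma^{i+1}\subset E_U$.

**Lemma 4.5.** Let $i\le i'$, and let $\gamma$ be a path in $\bigcup U_{i'm}$ that avoids the vertices of level $i'm$. Assume that the endpoints of $\gamma$ lie in $\Gamma^i$, and that every point of $\gamma\setminus\Gamma^i$ is regular at some step in $[i,i']$. Let $\mathcal N$ be the union of the cores of the good cubes of $U_{i'm}$ within distance $M^{-i}$ of $\gamma$. Then the endpoints lie in one component of $\mathcal N$.

*Proof.* We use downward induction on $i$. The set $\mathcal N$ contains $\gamma\cap\Gamma^i$ and has finitely many components. So it suffices to join $\gamma(s)$ to $\gamma(t)$ in $\mathcal N$ for each complementary interval $(s,t)$ of $\gamma^{-1}(\Gamma^i)$.

Suppose that some $\gamma(u)$, $s<u<t$, is regular at step $i$. By Lemma 4.2(b), $\gamma([s,t])\subset B(\gamma(u),M^{-i})$. The cubes of $U_{im}$ meeting $\gamma([s,t])$ are then good and connected under adjacency. Their cores give the required connection.

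Otherwise $i<i'$, and the induction hypothesis for $i+1$ applies to $\gamma|_{[s,t]}$. ∎

## 5. The order of growth

For $Q\in\mathcal Q_k$ and $n\ge k$, let $L_n(Q)$ be the least number of links of an $n$-chain in $E_{\mathcal B_3(Q)}$ that meets $Q$ and has diameter at least $N^{-k}$.

Consider an $n$-chain in $E_{\mathcal Q_k}$ with $s$ links and diameter at least $N^{-k}$. Let $\xi$ be the animal of level $k$ cubes that it meets. Each $Q\in\xi$ meets a subchain of diameter between $N^{-k}$ and $2N^{-k}$, and a link belongs to such subchains for boundedly many $Q$. Hence, with $c=c(d)$,
$$s\ge c\sum_{Q\in\xi}L_n(Q).\tag{5.1}$$

Define
$$q_n=\mathbb E\big[Y_n(Q_0)^a\mid Q_0\text{ is good}\big]^{1/a},$$
and put $q_n=1$ for $n<0$. This sequence is non-decreasing, with $q_0=1$ and $q_n\ge N^n$. The following proposition is proved in Appendix B. The constant $\varepsilon_0$ comes from Lemma 7.1.

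**Proposition 5.1.** There are $\Theta$, $m$ and $p_0<1$ such that, for $p_0<p<1$ and all $n\ge0$,
$$\mathbb P\big(L_n(Q_0)<q_n/\Theta\big)\le\varepsilon_0\qquad\text{and}\qquad M^{1/2}q_n\le q_{n+m}\le M^dq_n.$$

We fix this $m$, increase $p_0$ so that Lemma 4.4 applies and $\beta\le1/4$, and fix $p\in(p_0,1)$.

For $Q\in\mathcal Q_k$ and $n\ge k$, let $X_n(Q)$ be the least $X\ge1$ such that the following hold for every $U\subset\mathcal B_5(Q)$.

- **(X1)** Each component of $E_U$ has $T_n^U$-diameter at most $Xq_{n-k}$.
- **(X2)** At most $X$ components of $E_U$ have diameter at least $N^{-k}$.
- **(X3)** Each $n$-chain in $E_U$ of diameter at least $5^{-d}N^{-k}$ has at least $q_{n-k}/X$ links.

**Proposition 5.2.** We have $\|X_n(Q)\|_b\le C$. The best constant in (X3) has uniformly bounded moments of every order.

*Proof.* By scaling, assume $Q=Q_0$.

We begin with (X3). Let $k\le n$ be large. A chain of diameter at least $5^{-d}$ meets an animal of at least $5^{-d}N^k$ cubes of level $k$. Apply Lemma 7.1(a), Proposition 5.1 and (5.1). Outside an event of probability $CN^{dk}\exp(-5^{-d}N^k)$, every such chain has at least $cq_{n-k}\ge cN^{-dk}q_n$ links. For $k>n$ the last bound holds trivially. This proves the claim about (X3).

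Let $i^*\ge8d/\eta$ be the least integer such that, for every $i\ge i^*$:

- each point of $\mathbf B$ is regular at a step in $[i,(1+\eta)i]$;
- $Y_n(R)\le M^{i/8}q_{n-im}$ for all $R\in\mathcal Q_{im}$ contained in $\mathbf B$.

Lemma 4.4 and Markov's inequality give $\mathbb P(i^*>i)\le CM^{-(a/8-d)i}$. Since $a/8-d>2db$, it suffices to prove (X1) and (X2) with $X=CM^{2di^*}$.

Put $i_{-1}=0$, $i_0=i^*$ and $i_{l+1}=\lfloor(1+\eta)i_l\rfloor$ for $l\ge0$. By Lemmas 3.2(a) and 4.2(b), a component of diameter at least 1 meets $\Gamma^{i_1}$. It therefore contains one of at most $CM^{di_1}$ cores. This proves (X2).

For $l\ge0$, let $\Phi_l$ be the supremum of $T_n^U(x,y)$ over points $x,y$ of a continuum $K\subset E_U$ with $\operatorname{diam}K\le2M^{-i_l}$. Define $\Phi_{-1}$ in the same way without the diameter restriction.

Let $l\ge-1$, and take such a $K$ with $\operatorname{diam}K>2M^{-i_{l+1}}$. The point $x$ is regular at some step in $[i_{l+1},i_{l+2}]$. Hence a subcontinuum of $K$ of diameter at most $2M^{-i_{l+1}}$ joins $x$ to a point $x'\in\Gamma^{i_{l+2}}$. Choose $y'$ similarly.

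By Lemma 3.2(b), $x'$ and $y'$ are joined by a vertex-avoiding path in the cubes of $U_{i_{l+3}m}$ that meet $K$. By Lemma 4.5, they are joined by cores of step $i_{l+3}$ inside a ball of radius $CM^{-i_l}$. Therefore
$$\Phi_l\le2\Phi_{l+1}+CM^{d(i_{l+3}-i_l)+i_{l+3}/8}\,q_{n-i_{l+3}m}.$$

For $l=-1$, the last term is at most $CM^{2di^*}q_n$. If $l\ge0$ and $2M^{-i_l}>N^{-n}$, then $i_lm\le n$, so $q_{n-i_{l+3}m}\le M^{-i_l/2}q_n$. Since $i_{l+3}\le(1+4\eta)i_l$, the last term is then at most $CM^{-i_l/4}q_n$.

At the first $l\ge0$ with $2M^{-i_l}\le N^{-n}$, we have $\Phi_l\le1$ and $2^l\le Cq_n$. As $i_l\ge l$ and $M$ is large, iteration gives $\Phi_{-1}\le CM^{2di^*}q_n$. ∎

**Lemma 5.3.** Let $n\ge k$, $U\subset\mathcal B_5(Q_0)$, and let $K\subset E_U$ be a continuum meeting the animal $\xi$ of level $k$ cubes.

(a) For $Q\in\xi$, the set $K\cap Q$ is covered by finitely many continua in $E_U$ whose $T_n^U$-diameters sum to at most $X_n(Q)^2q_{n-k}$.

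(b) With probability at least $1-CN^{-k/2}$, the following hold for all such $U$ and $K$. The $T_n^U$-diameter of $K$ is at most $Cq_{n-k}(\#\xi+N^{k/2})$. If $K$ is an $n$-chain with $s$ links, then $\#\xi\le C(s/q_{n-k}+N^{k/2})$.

*Proof.* Let $V=U_k\cap\mathcal B_2(Q)$. If $K\subset\bigcup\mathcal B_1(Q)$, then $K$ lies in one component of $E_V$. Otherwise, by Lemma 3.2(a), each point of $K\cap Q$ lies in a component of $E_V$ of diameter at least $N^{-k}$. Thus (a) follows from (X1) and (X2).

By Lemma 7.1(b), with the stated probability every animal satisfies $\sum_{Q\in\xi}X_n(Q)^2\le C(\#\xi+N^{k/2})$. The first claim of (b) now follows from (a) and Lemma 3.2(c). For the second, we may assume $\#\xi>\max\{N^{k/2},3^d\}$. By (5.1), (X3) and the Cauchy–Schwarz inequality,
$$s\ge cq_{n-k}\sum_{Q\in\xi}\frac1{X_n(Q)}\ge cq_{n-k}\frac{(\#\xi)^2}{\sum_{Q\in\xi}X_n(Q)}\ge cq_{n-k}\,\#\xi.\qquad∎$$

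**Proposition 5.4.** There is $\lambda>N$ such that $c\lambda^n\le q_n\le C\lambda^n$ for all $n\ge0$.

*Proof.* Let $k$ be large. With positive probability, all of the following hold: $Q_0$ is good; $X_k(Q_0),X_{n+k}(Q_0)\le C$; and Lemma 5.3(b) applies at level $k$ to both resolutions $k$ and $n+k$. On this event take $x,y\in\Gamma_{Q_0}$ with $|x-y|=1$. Then $T_k(x,y)$ is comparable to $q_k$, and $T_{n+k}(x,y)$ is comparable to $q_{n+k}$.

A geodesic of resolution $k$ meets at most $Cq_k$ cubes of level $k$. Hence $q_{n+k}\le Cq_nq_k$.

A geodesic of resolution $n+k$ meets at least $N^k$ such cubes, and so it meets at most $Cq_{n+k}/q_n$ of them. Hence $q_k\le Cq_{n+k}/q_n$.

For bounded $k$, both inequalities follow from Proposition 5.1. Fekete's lemma, applied to $\log(Cq_n)$ and $-\log(cq_n)$, gives $\lambda\ge N$ with $c\lambda^n\le q_n\le C\lambda^n$.

Suppose $\lambda=N$. Then, with positive probability, for infinitely many $n$ the set $E$ contains an $n$-chain of at most $CN^n$ links whose endpoints are at distance 1. The associated broken lines have bounded length. A subsequence converges to a non-constant Lipschitz curve in $E$. This is impossible: by [BJJKP, Section 4], for $p<1$ almost surely every Lipschitz curve meets $E$ in a set of $\mathcal H^1$-measure zero. ∎

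Set
$$D=\frac{\log\lambda}{\log N},\qquad\rho_n^U=\lambda^{-n}T_n^U.$$
From now on we replace $q_{n-k}$ by $\lambda^{n-k}$ in the definition of $X_n(Q)$ and in Lemma 5.3. This affects only constants.

By (X1) and a union bound, the following holds for $n\ge k$ with probability at least $1-CN^{-k}$. For all $U\subset\mathcal B_5(Q_0)$,
$$\rho_n^U(x,y)\le N^{-k/2}\quad\text{if $x,y$ lie in a continuum in $E_U$ of diameter at most }4N^{-k}.\tag{5.2}$$

## 6. Convergence

For $Q\in\mathcal Q_k$, $n,n'\ge k$ and $\kappa\ge0$, define
$$W^\kappa_{n,n'}(Q)=\lambda^k\sup\big(\rho^U_{n'}(x,y)-\kappa\rho_n^U(x,y)\big)_+.$$
The supremum is over all $U\subset\mathcal B_5(Q)$ and all $x,y$ in a common component of $E_U$. We omit $Q$ when $Q=Q_0$.

By scaling, $W^\kappa_{n,n'}(Q)$ has the law of $W^\kappa_{n-k,n'-k}$. Since $W^\kappa_{n,n'}\le X_{n'}(Q_0)$, these variables tend to zero in probability exactly when they do so in $L^{8d}$.

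**Lemma 6.1.** If $\|W^\kappa_{n,n'}\|_{8d}\le w$, then for each $k\ge1$, with probability at least $1-CN^{-k/2}$,
$$W^{\kappa+Cw}_{n+k,n'+k}\le CwN^{-k/2}.$$
The constant $C$ does not depend on $n,n',k,\kappa$ or $w$.

*Proof.* Take a geodesic of resolution $n+k$ from $x$ to $y$ in $E_U$, and let $\xi$ be its animal of level $k$. Cut it into consecutive pieces of diameter at most $2N^{-k}$, all but the last having diameter at least $N^{-k}$. Assign each piece to a cube $Q\in\xi$ containing its starting point. The piece then lies in $E_V$, where $V=U_k\cap\mathcal B_3(Q)$.

Write $X(Q)=X_{n+k}(Q)$ and $W(Q)=W^\kappa_{n+k,n'+k}(Q)$. Apart from the last piece, the pieces assigned to $Q$ lie in at most $X(Q)$ components of $E_V$. Since the chain is a geodesic, the pieces in one component have at most $X(Q)\lambda^n$ links together. Each of them has at least $\lambda^n/X(Q)$ links. So at most $2X(Q)^3$ pieces are assigned to $Q$.

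Applying the definition of $W(Q)$ to the endpoints of each piece gives
$$\rho^U_{n'+k}(x,y)\le\kappa\rho^U_{n+k}(x,y)+2\lambda^{-k}\sum_{Q\in\xi}X(Q)^3W(Q).$$
Hölder's inequality yields $\|X(Q)^3W(Q)\|_{4d}\le Cw$. By Lemmas 7.1(b) and 5.3(b), with the stated probability the last term is at most
$$Cw\lambda^{-k}(\#\xi+N^{k/2})\le Cw\big(\rho^U_{n+k}(x,y)+N^{-k/2}\big).\qquad∎$$

Given sequences $n_i,n_i'\to\infty$, call $\kappa$ *admissible* if $W^\kappa_{n_i,n_i'}\to0$ in probability. Call it *reverse admissible* if $W^\kappa_{n'_i,n_i}\to0$ in probability. The following proposition is proved in Appendix C.

**Proposition 6.2.** Suppose that $\kappa$ is admissible, $\kappa'$ is reverse admissible, and $\kappa\kappa'>1$. Then, along a subsequence, some number smaller than $\kappa$ is admissible or some number smaller than $\kappa'$ is reverse admissible.

We can now prove the main theorem.

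**Theorem 6.3.** Let $d,N\ge2$. There is $p_0<1$ such that for every $p\in(p_0,1)$ there is $D>1$ for which the following hold almost surely.

(i) $T_n(x,y)$ is finite exactly when $x$ and $y$ lie in the same component of $E$. On the set of such pairs, $N^{-nD}T_n$ converges uniformly to a bounded function $\rho$.

(ii) On each component of $E$, the function $\rho$ is a geodesic metric inducing the Euclidean topology.

(iii) For every $\varepsilon>0$ there is a random $c_\varepsilon>0$ such that $\rho(x,y)\ge c_\varepsilon|x-y|^{D+\varepsilon}$ for all these pairs.

*Proof.* Finiteness follows from (X1). We first show that
$$W^1_{n,n'}\to0\quad\text{in probability as }n,n'\to\infty.\tag{6.1}$$

Take any sequences $n_i,n_i'\to\infty$. Apply Lemma 6.1 with $\kappa=0$ and $k=\min\{n_i,n_i'\}$ to the pair $(n_i-k,n_i'-k)$. It shows that some finite number is admissible. By symmetry, some finite number is reverse admissible.

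No $\kappa<1$ is admissible. Otherwise, fix a large $i$ and put $h=n_i'-n_i$. Lemma 6.1 then gives $\tilde\kappa<1$ such that $W^{\tilde\kappa}_{k,k+h}\to0$ as $k\to\infty$. For each fixed $J$, we get $\rho_{k+Jh}\le\tilde\kappa^J\rho_k+o(1)$ in probability. But with probability at least $1/2$ there are $x,y\in\Gamma_{Q_0}$ with $\rho_k(x,y)\le C$ and $\rho_{k+Jh}(x,y)\ge c$, where $c$ and $C$ do not depend on $k$ or $J$. This is a contradiction for large $J$. Likewise, no number below 1 is reverse admissible.

Pass to a subsequence along which $\|W^\kappa_{n_i,n_i'}\|_{8d}$ and $\|W^\kappa_{n_i',n_i}\|_{8d}$ converge for every rational $\kappa$. Let $\kappa$ and $\kappa'$ be the infima of the admissible and reverse admissible numbers. They are attained, because
$$W^\kappa_{n,n'}\le W^{\kappa+\varepsilon}_{n,n'}+\varepsilon X_n(Q_0).$$
Neither infimum decreases along a further subsequence. Proposition 6.2 gives $\kappa\kappa'\le1$, so $\kappa=\kappa'=1$. This proves (6.1).

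By (6.1), $\rho_n$ converges in probability, uniformly on connected pairs, to a bounded function $\rho$. Given $\varepsilon>0$, choose $n$ such that $\|W^1_{n,n'}\|_{8d}$ and $\|W^1_{n',n}\|_{8d}$ are at most $\varepsilon$ for all $n'\ge n$. Apply Lemma 6.1 and let $n'\to\infty$. With probability at least $1-CN^{-k/2}$,
$$\rho_{n+k}\le(1+C\varepsilon)\rho+CN^{-k/2}\qquad\text{and}\qquad\rho\le(1+C\varepsilon)\rho_{n+k}+CN^{-k/2}.$$
The Borel–Cantelli lemma proves (i).

All moments of the constant in (X3) are bounded. Hence, for $n\ge k$, with probability at least $1-C_\varepsilon N^{-k}$ we have $\rho_n(x,y)\ge N^{-k(D+\varepsilon)}$ whenever $|x-y|\ge N^{-k}$. Letting $n\to\infty$ and using Borel–Cantelli gives (iii). In the same way, (5.2) holds for $\rho$ for all large $k$.

By (iii), $\rho$ is a metric on each component, and convergence in $\rho$ implies Euclidean convergence. Conversely, let $x_i\to x$ in a non-trivial component. Take a large $k$, put $Q=Q_k(x)$, and let $V$ consist of the cubes of $\mathcal B_3(Q)$ that are open in $Q_0$. For large $i$, the point $x_i$ lies in a component of $E_V$ of diameter at least $N^{-k}$. There are finitely many of these by (X2), and they are closed. So for large $i$ the one containing $x_i$ also contains $x$. As $k$ is arbitrary, (5.2) gives $\rho(x_i,x)\to0$.

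Each component is thus compact in the metric $\rho$. Geodesic chains provide approximate midpoints, so $\rho$ is a geodesic metric. ∎

**Corollary 6.4.** For $p_0<p<1$, the following hold almost surely.

(a) If a component of $E$ joins two given opposite faces of $Q_0$, then the least number of links in an $n$-chain joining them is $(T+o(1))N^{nD}$ for some random $T\in(0,\infty)$.

(b) Any two points of a component are joined in $E$ by a curve that is $\alpha$-Hölder for every $\alpha<1/D$. No non-constant curve in $E$ is uniformly $\alpha$-Hölder with $\alpha>1/D$.

*Proof.* Claim (a) follows from (i) and (iii). For (b), take a $\rho$-geodesic parametrised by $\rho$-length and use (iii). Two points of a uniformly $\alpha$-Hölder curve in $E$ satisfy $T_n\le CN^{n/\alpha}$. If $\alpha>1/D$, their $\rho$-distance is therefore zero. ∎

The event in (a) has probability at least $1-\beta$, since it contains the event that $Q_0$ is good. Our proof leaves the following open.

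**Question 6.5.** Does Theorem 6.3 hold throughout the supercritical phase? Does the graph distance on the $n$-th approximation of $E$ converge, after rescaling, to a multiple of $\rho$?

## 7. Appendix A: Lattice animals

A family of random variables or events indexed by $\mathbb Z^d$ is *local* if the one at $x$ is determined by independent data attached to the sites within distance 20 of $x$. Part (b) below is a version of the greedy lattice animal bound of [CGGK].

**Lemma 7.1.** (a) There is $\varepsilon_0=\varepsilon_0(d)\in(0,1/4)$ with the following property. Let $(A_x)$ be local events of probability at most $2\varepsilon_0$, and let $s\ge1$. With probability at least $1-e^{-s}$, every animal that contains a given site and has at least $s$ elements has $A_x$ occurring on at most half of its elements.

(b) Let $(V_x)$ be local and non-negative, with $\|V_x\|_{4d}\le v$. With probability at least $1-CL^{-1/2}$, every animal $\xi$ in a given box of side $L$ satisfies
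$$\sum_{x\in\xi}V_x\le Cv(\#\xi+L^{1/2}).$$

*Proof.* At most $C^s$ animals of size $s$ contain a given site. The lattice splits into $41^d$ classes, on each of which the variables are independent. A union bound gives (a).

For (b), assume $v=1$. With probability at least $1-L^{-d/3}$, all $V_x$ in the box are at most $L^{1/3}$. Fix $j\ge0$ with $2^j\le L^{1/3}$, and tile the lattice with blocks of side $4^j$. Let $Z_B$ count the sites of the block $B$ where $V_x>2^j$. Then $\mathbb EZ_B\le1$.

Hölder's inequality over the $41^d$ classes gives $\mathbb E\exp(c\sum Z_B)\le e^{2s}$ for any $s$ distinct blocks. So, with probability at least $1-1/L$, every animal of $s$ blocks meeting the box has $\sum Z_B\le C(s+\log L)$.

An animal $\xi$ meets at most $C(1+4^{-j}\#\xi)$ blocks, and these form an animal. Summing over $j$,
$$\sum_{x\in\xi}V_x\le\#\xi+C\sum_j2^j(4^{-j}\#\xi+\log L)\le C(\#\xi+L^{1/2}).\qquad∎$$

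We also use Talagrand's convex distance inequality [T, Theorem 4.1.1] in the following form.

**Lemma 7.2.** Let $A,B$ be events in a finite product of probability spaces. Suppose that each $\omega\in A$ has a set of at most $s$ coordinates in which every $\omega'\in B$ differs from $\omega$ in at least $u$ places. Then $\mathbb P(A)\mathbb P(B)\le\exp(-u^2/4s)$.

## 8. Appendix B: Proof of Proposition 5.1

We choose, in this order, $\Theta=\Theta(d)$, a large integer $\ell$, then $m$, and finally $p_0$.

Condition on $Q_0$ being good and on the position of its bad cell, if there is one. The other cells are then independent and conditioned to be good. By Lemma 3.2(c), $q_{n+m}\le M^dq_n$.

If $n<m$, then $L_n(Q_0)\ge N^n$. Two good cells are joined by a path of at most $CM$ good cells, and the cores of $N^{m-n}$ consecutive cells form a link. Hence $q_n\le CN^n$, and the probability bound holds for such $n$ if $\Theta\ge C$.

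Now assume the probability bound for $n$. We prove it for $n+m$, together with $q_{n+m}\ge M^{1/2}q_n$. Write $q=q_n$, and rescale so that cells become unit cubes, indexed by $\mathbb Z^d$. Let $\mathbb P^g$ be the product law in which every unit cube is conditioned to be good. Under $\mathbb P^g$ we have $\|Y_n\|_a=q$. If $\beta$ is small, we also have $\mathbb P^g(L_n<q/\Theta)\le2\varepsilon_0$.

**Step 1: concentration.** Let $f(x,y)$ be the least number of links of an $n$-chain from $\Gamma_x$ to $\Gamma_y$ in the whole space. Let $\mu(v)$ be the smallest median of $f(0,v)$ under $\mathbb P^g$. Put
$$\Lambda=\mathcal B_{\ell^2}(0),\qquad\Lambda'=\mathcal B_{10\ell}(0),\qquad H=\ell^{1/8}q.$$
Let $\Omega_0$ be the event that $Y_n\le H$ on $\Lambda$, and that every animal in $\Lambda$ with at least $\ell$ elements has $L_n\ge q/\Theta$ on at least half of them. By Markov's inequality and Lemma 7.1(a), $\mathbb P^g(\Omega_0)\to1$ as $\ell\to\infty$. Here and below, such limits are uniform in $n$, $m$ and $p$.

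Let $x,y\in\Lambda'$. On $\Omega_0$, following cores gives $f(x,y)\le C\ell H$. By (5.1), a minimising chain meets at most $C\Theta\ell^{9/8}$ unit cubes. In particular, it stays well inside $\Lambda$.

Take $\omega,\omega'\in\Omega_0$ and a minimising chain for $\omega$. Let $\Delta$ be the set of cubes met by this chain in which $\omega$ and $\omega'$ differ. The links that avoid these cubes are also present in $\omega'$. The other links meet only cubes within lattice distance 2 of $\Delta$. Lemmas 3.2(b) and 4.3, applied in $\omega'$, give
$$f(x,y)(\omega')\le f(x,y)(\omega)+CH(\#\Delta+1).$$

Apply Lemma 7.2 twice, with $s=C\Theta\ell^{9/8}$ and $u=c\ell^{5/8}$, to the intersections of $\Omega_0$ with lower and upper level sets of $f(x,y)$. We obtain
$$\mathbb P^g\big(\Omega_0\cap\{|f(x,y)-\mu(y-x)|\ge\ell^{3/4}q\}\big)\le8\exp(-c\ell^{1/8}/\Theta).$$
Let $\Omega_1$ be the part of $\Omega_0$ on which $|f(x,y)-\mu(y-x)|<\ell^{3/4}q$ for all $x,y\in\Lambda'$. Then $\mathbb P^g(\Omega_1)\to1$ as $\ell\to\infty$.

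**Step 2: comparison of directions.** Put $t=\mu(2\ell e_1)$. Evaluating on $\Omega_1$ and using (5.1), we get for large $\ell$
$$t\ge c\ell q/\Theta.\tag{8.1}$$
If $v_1=|v|=\ell$, then $\mu(2\ell e_1-v)=\mu(v)$ by reflection symmetry. On $\Omega_1$,
$$f(0,2\ell e_1)\le f(0,v)+H+f(v,2\ell e_1).$$
By symmetry, $\mu(v)\ge t/2-2\ell^{3/4}q$ for every $v$ with $|v|=\ell$.

Now use Lemma 4.3 with two cubes, together with (8.1). For large $\ell$, on $\Omega_1$, every chain that meets $[0,3\ell]^d$ and has diameter at least $3\ell$ has at least $t/3$ links. Indeed, such a chain meets two cubes of $\Lambda'$ at lattice distance exactly $\ell$.

Let $S(x,i)$ be $Y_n(x)$ plus the least number of links joining $\Gamma_x$ to $\Gamma_{x+2\ell e_i}$ in $E_{\mathcal B_{\ell^2}(x)}$. Then $\|S(x,i)\|_a\le C\ell q$, and $S(0,1)\le2t$ on $\Omega_1$. By (8.1), we can fix $\ell$ so large that
$$\mathbb E^gS(x,i)\le3t\qquad\text{and}\qquad\mathbb P^g(\Omega_1^c)\le\varepsilon_0.$$

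**Step 3: the lower bound.** Tile space with blocks of side $3\ell$. Call a block *cheap* if it meets an $n$-chain of diameter at least $3\ell$ with fewer than $t/3$ links. These events are local on the lattice of blocks. Under the unconditioned law, each has probability at most $\varepsilon_0+C\ell^d\beta\le2\varepsilon_0$, provided $\beta$ is small.

A chain counted by $L_{n+m}(Q_0)$ meets, after rescaling, an animal of at least $M/(3\ell)$ blocks. Use Lemma 7.1(a) and the argument for (5.1). For large $M$,
$$\mathbb P\big(L_{n+m}(Q_0)<cMt/\ell\big)\le\varepsilon_0.\tag{8.2}$$
On a good cube, $Y_{n+m}\ge L_{n+m}$. So (8.1) and (8.2) give $q_{n+m}\ge cMq/\Theta\ge M^{1/2}q$ for large $M$.

**Step 4: the upper bound.** Condition again on $Q_0$ being good and on the position of its bad cell. Call the segment from $x$ to $x+2\ell e_i$ *available* if $\mathcal B_{\ell^2}(x)$ lies in the big cube and avoids the bad cell.

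Any two good cells can be joined by at most $C$ straight runs of available segments and at most $C\ell^2$ further good cells, using at most $CM/\ell$ segments in total. To see this, move away from the boundary, adjust the coordinates one at a time, and use single steps near the bad cell.

Along a run, the variables $S(x,i)$ have a finite range of dependence. By the Marcinkiewicz–Zygmund inequality, their centred sum has $L^a$ norm at most $C_\ell M^{1/2}q$. There are at most $dM^{d+1}$ runs. Also $\|\max Y_n\|_a\le M^{d/a}q$, where the maximum is over the cells. Hence
$$q_{n+m}\le CMt/\ell+C_\ell M^{1/2+(d+1)/a}q\le C'Mt/\ell$$
for large $M$, by (8.1).

The constant $C'$ and the constant $c$ in (8.2) depend only on $d$. Choosing $\Theta\ge C'/c$ at the outset closes the induction. ∎

## 9. Appendix C: Proof of Proposition 6.2

Write $n=n_i$, $n'=n_i'$, $\sigma=\rho^U_n$ and $\sigma'=\rho^U_{n'}$. The *length* of an $n$-chain is $\lambda^{-n}$ times its number of links, and similarly for $n'$. Geodesics have resolution $n$ unless stated otherwise. The index $i$ is always taken large after all other parameters are fixed. Choose $r$ with $1/\kappa'<r<\kappa$.

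**Step 1: rows.** Call a cube $S$ *nice* if it is good and satisfies (X1) and (X3) for $U=\{S\}$, at both resolutions, with $X=A_0$. This depends only on the configuration in $S$. Fix $A_0$ so that it has probability at least $1/2$.

A *row* is a sequence $S_1,\dots,S_{s_0}$ of consecutive level $j$ cubes along the first axis. A chain *crosses* the row if it has a subchain in $\bigcup_uE_{S_u}$ joining $S_1$ and $S_{s_0}$. Let $\lambda^{-j}G$ and $\lambda^{-j}G'$ be the least lengths of such subchains at resolutions $n$ and $n'$. If all cubes of the row are nice, then $G,G'\ge(s_0-2)/A_0$. Fix $s_0$ so large that, in this case,
$$(\kappa-r)G\ge2(\kappa+1)A_0+1\qquad\text{and}\qquad(\kappa'-1/r)G'\ge2(\kappa'+1)A_0+1.$$

Given that the row is nice, one of the events $\{G'\le rG\}$ and $\{G\le G'/r\}$ has probability at least $1/2$. Pass to a diagonal subsequence, and exchange the two resolutions if necessary. We may then assume that, for infinitely many $j$, the first event has conditional probability at least $1/2$ for all large $i$. Only these $j$ are used below. We will show that $\kappa$ can be decreased.

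Call a row *efficient* if its cubes are nice and $G'\le rG$. By Lemma 4.2(b), every crossing of such a row meets the cores of $S_2$ and $S_{s_0-1}$. Suppose that an $n$-chain does so at $u$ and $v$, and let $\theta$ be the length of its subchain between these points. These two cores meet $S_1$ and $S_{s_0}$, respectively, so $\lambda^j\theta\ge G-2A_0$. Using an optimal $n'$-crossing, we get $\lambda^j\sigma'(u,v)\le G'+2A_0$. Therefore
$$\sigma'(u,v)\le\kappa\theta-\lambda^{-j}.\tag{9.1}$$

**Step 2: suitable cubes and tubes.** Given $A_1$ and $h$, put $\delta=10^{-d-1}/A_1$. Call $Q\in\mathcal Q_k$ *suitable* if:

- $X_n(Q)\le A_1$;
- any two points of $Q$ are regular at a common level in $I=\{k+hm,k+(h+1)m,\dots,k+2hm\}$;
- $Y_n(R)\le\delta\lambda^{n-k}$ for every cube $R\subset\bigcup\mathcal B_1(Q)$ with level in $I$.

The probability of being unsuitable is as small as we wish if $A_1$ and then $h$ are large. This follows from Proposition 5.2, Lemma 4.4 and Markov's inequality.

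Put $V(Q)=X_n(Q)^2$ if $\mathcal B_2(Q)$ contains an unsuitable cube, and $V(Q)=0$ otherwise. Then $\|V(Q)\|_{4d}$ is also as small as we wish. By Lemmas 7.1(b) and 5.3(b), we can fix $A_1$ and $h$ so that the following holds with probability at least $1-CN^{-k/2}$. Every geodesic, with endpoints $x,y$ and level $k$ animal $\xi$, satisfies
$$\lambda^{-k}\sum_{Q\in\xi}V(Q)\le\tfrac12\sigma(x,y)+N^{-k/2}.\tag{9.2}$$

Let $j=k+j_0$, where $j_0\ge(2h+2)m$ is a large multiple of $m$. Fix a level $j$ row at the centre of each $Q\in\mathcal Q_k$. A *tube* in $Q$ consists of this row and two paths of adjacent level $j$ cubes, the *arms*. The arms start at $S_1$ and $S_{s_0}$ and end at cubes meeting $\partial Q$, the *mouths*. We require that:

- the arms are disjoint as subsets of $\mathbb R^d$;
- only their first cubes meet $S_2\cup\dots\cup S_{s_0-1}$;
- only the mouths meet $\partial Q$;
- the tube has at most $C_1N^{j_0}$ cubes, where $C_1=C_1(d)$.

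Take two level $j$ cubes in $Q$ that meet $\partial Q$, are at least $10N^{-j}$ apart, and are each adjacent to a cube in the interior of $Q$. For large $j_0$ and a suitable $C_1$, they are the mouths of a tube. Indeed, lead the arms a few steps inwards, then disjointly along the inside of the boundary to opposite sides, and then straight to the row.

Since $\lambda>N$, we may fix $j_0$ so that
$$C_1N^{j_0}A_0\lambda^{-j}\le\delta\lambda^{-k}.\tag{9.3}$$

For a tube $\tau$, let $\mathcal P_\tau$ be the following event on the configuration in $Q$: the level $j$ cubes open in $Q$ are exactly those of $\tau$, all of them are nice, and the row is efficient. Since $0<p<1$, we have $\mathbb P(\mathcal P_\tau)\ge\pi_0>0$, where $\pi_0$ does not depend on $k$ or $i$. These events are disjoint for tubes with different sets of cubes.

**Step 3: inserting a tube.** Let $\mathcal G_k$ be the event that each point of $\mathbf B$ is regular at some level in $[k/3,k]$, and that all cubes in $\mathbf B$ of these levels have $Y_{n'}\le N^{-k/6}\lambda^{n'}$. Its probability tends to 1 as $k\to\infty$, uniformly in large $i$. Put $\zeta_k=8^dN^{-k/6}$.

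**Lemma 9.1.** Let $U\subset\mathcal B_5(Q_0)$, and let $Q\in U_k$ be suitable. Let $x,y\in E_U$ be at distance at least $3N^{-k/3}$ from $Q$. Suppose that some geodesic from $x$ to $y$ meets $E_Q$ in a set of diameter at least $5^{-d}N^{-k}$. Then there is a tube $\tau$ with the following properties. Replace the configuration in $Q$ by any configuration in $\mathcal P_\tau$, and mark the new objects by a star.

(a) We have $\sigma_*(x,y)\le\sigma(x,y)$, and every new geodesic from $x$ to $y$ crosses the row.

(b) If the original configuration is in $\mathcal G_k$, then $\sigma'_*(x,y)\ge\sigma'(x,y)-\zeta_k$.

*Proof.* Put $F=E_{U_k\setminus\{Q\}}$. This set is unaffected by the replacement. Stop the given geodesic at $E_Q$, starting from each end. We get chains in $F$ from $x$ to $x_1$ and from $y$ to $y_1$, where $x_1,y_1\in F\cap E_Q$. By (X3), their total length is at most
$$\sigma(x,y)-\lambda^{-k}/A_1+2\lambda^{-n}.$$

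Let $l\in I$ be a common regular level for $x_1$ and $y_1$. The point $x_1$ lies in cubes $R_x,R'_x\in U_l$ with $R_x\not\subset Q$ and $R'_x\subset Q$. It is not a vertex, so these cubes share an edge.

Following good cells along this edge, away from its ends, we find a good level $j$ cube $\tilde S\subset R_x$ with $\Gamma_{\tilde S}\subset\Gamma_{R_x}$. As the first mouth, take the level $j$ cube of $R'_x$ containing the same piece of the edge. Define $R_y$, $R_y'$ and the second mouth in the same way. At the last subdivision there are at least $M-3$ choices, so the mouths can be taken $10N^{-j}$ apart. Let $\tau$ be a tube with these mouths.

Apply Lemma 4.3 to the cubes of $U_l$ outside $Q$. It lets us reach $\Gamma_{R_x}$ from $x$, and $\Gamma_{R_y}$ from $y$, at an extra cost of $7^d\delta\lambda^{-k}$ each, including any travel inside these two cores. By Lemma 4.2(a), they meet the new cores of the mouths. By (9.3), the cores along the tube cost at most $\delta\lambda^{-k}$. Hence
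$$\sigma_*(x,y)\le\sigma(x,y)-\lambda^{-k}/A_1+(2\cdot7^d+2)\delta\lambda^{-k}.\tag{9.4}$$

Now consider a new chain from $x$ to $y$ that does not cross the row. Each maximal run of its links meeting $E_Q^*$ begins and ends at the same mouth. Discard everything between the first and last runs at the mouth that is reached first. Then do the same for the other mouth in what remains. After stopping at $E_Q^*$, we are left with at most three chains in $F$. They join $x$ to $y$ by way of $R'_x$ and $R'_y$, and have at most two additional links.

Apply Lemma 4.3 in the *original* configuration, with $V=U_l$. It shows that the length of the new chain is at least
$$\sigma(x,y)-(2\cdot7^d+1)\delta\lambda^{-k}.$$
By the choice of $\delta$, this exceeds the right side of (9.4). This proves (a).

For (b), take a new geodesic of resolution $n'$. We may assume that it meets $E_Q^*$, and we stop it there from both ends. Choose a level in $[k/3,k]$ at which the centre of $Q$ was originally regular. Apply Lemma 4.3 in the original configuration to the single ancestor of $Q$ at this level. ∎

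**Step 4: counting.** Fix a large multiple $k_1$ of $m$, a family $U\subset\mathcal B_5(Q_0)$, and cubes $P,P'\in\mathcal Q_{k_1}$. When $P$ and $P'$ are good members of $U_{k_1}$, let $x$ and $y$ be the lexicographically smallest points of their cores. We call these *test points*, and abbreviate $\sigma=\sigma(x,y)$ and $\sigma'=\sigma'(x,y)$.

Let $0<c_0\le\min\{1,\kappa\}$; it will be fixed below. For $t>0$, let $H_t$ be the event that $x$ and $y$ are defined, lie in one component of $E_U$, and satisfy
$$\sigma'\ge(\kappa-c_0)\sigma+t.$$
The function $\phi(t)=\limsup_i\mathbb E[\sigma\mathbf 1_{H_t}]$ is bounded and non-increasing. Admissibility of $\kappa$ implies that $\sigma\ge t/2$ on $H_t$, outside an event whose probability tends to 0 as $i\to\infty$. Put $t_1=N^{-k_1/2}$, let $t\ge t_1$, and take $k$ much larger than $k_1$.

Call $Q\in U_k$ *marked* if all of the following hold:

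- $Q$ is suitable;
- $Q$ is not contained in a cube of $\mathcal B_1(P)\cup\mathcal B_1(P')$;
- some geodesic from $x$ to $y$ meets $E_Q$ in a set of diameter at least $5^{-d}N^{-k}$.

Take a geodesic $K$ with level $k$ animal $\xi$. Cover the part of $K$ in the cubes of $\mathcal B_2(P)\cup\mathcal B_2(P')$ using Lemma 5.3(a) at level $k_1$. Cover the rest using the same lemma at level $k$.

Let $Q$ be one of the level $k$ cubes used. Near $Q$ there is a subcontinuum of $K$ of diameter at least $N^{-k}$ that is covered by the $5^d$ sets $E_{Q'}$, $Q'\in U_k\cap\mathcal B_2(Q)$. One of these sets meets it in a set of diameter at least $5^{-d}N^{-k}$. So if $V(Q)=0$, then $\mathcal B_2(Q)$ contains a marked cube. Lemma 3.2(c) gives
$$\sigma\le C\lambda^{-k_1}\max_RX_n(R)^2+\lambda^{-k}\Big(5^dA_1^2\,\#\{\text{marked cubes}\}+\sum_{Q\in\xi}V(Q)\Big),$$
where $R$ runs over the level $k_1$ cubes in $\mathbf B$.

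By Proposition 5.2, $\max_RX_n(R)\le N^{k_1/8}$ outside an event of probability $CN^{-24dk_1}$. In that case the first term is at most $t/10$. If also (9.2) holds and $\sigma\ge t/2$, there are at least $c_1\lambda^k\sigma$ marked cubes, where $c_1=(4\cdot5^dA_1^2)^{-1}$. Using the Cauchy–Schwarz inequality on the exceptional events, we obtain
$$\sum_Q\mathbb P\big(H_t\cap\mathcal G_k\cap\{Q\text{ marked}\}\big)\ge c_1\lambda^k\big(\mathbb E[\sigma\mathbf 1_{H_t}]-CN^{-12dk_1}-o(1)\big).\tag{9.5}$$
Here $o(1)\to0$ as $i\to\infty$ and then $k\to\infty$.

Let $\mathcal S_Q$ be the event that $Q\in U_k$, that some $\mathcal P_\tau$ occurs in $Q$, and that every geodesic from $x$ to $y$ crosses its row. Changing the configuration in a marked cube does not change $x$ or $y$.

Suppose that $H_t\cap\mathcal G_k$ occurs and $Q$ is marked. By Lemma 9.1, the configuration outside $Q$ has the following property: for some $\tau$, completing it by almost any element of $\mathcal P_\tau$ gives a configuration in $H_{t-\zeta_k}\cap\mathcal S_Q$. The configurations inside and outside $Q$ are independent. Therefore
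$$\pi_0\,\mathbb P\big(H_t\cap\mathcal G_k\cap\{Q\text{ marked}\}\big)\le\mathbb P(H_{t-\zeta_k}\cap\mathcal S_Q).\tag{9.6}$$

Let $Z\le CN^{dk}$ be the number of cubes for which $\mathcal S_Q$ occurs. A geodesic has $Z$ disjoint subchains satisfying (9.1). Apply the definition of $W^\kappa_{n,n'}$ to the $Z+1$ parts between them. This gives
$$\lambda^{-j}Z\le\kappa\sigma-\sigma'+CN^{dk}\big(W^\kappa_{n,n'}+\lambda^{-n}\big).$$
The last term tends to 0 in $L^1$ as $i\to\infty$. On $H_{t-\zeta_k}$ we have $\kappa\sigma-\sigma'\le c_0\sigma$. Hence
$$\limsup_i\sum_Q\mathbb P(H_{t-\zeta_k}\cap\mathcal S_Q)\le c_0\lambda^{j}\phi(t-\zeta_k).\tag{9.7}$$

Now fix $c_0$ so that $c_0\lambda^{j_0}\le c_1\pi_0/2$. This choice does not depend on $k_1$, $U$, $P$ or $P'$. Combine (9.5)–(9.7) and let $k\to\infty$. For all $t>t'\ge t_1$,
$$\phi(t)\le\tfrac12\phi(t')+CN^{-12dk_1}.$$
Iterating over arbitrarily many values between $t_1$ and $2t_1$ gives $\phi(2t_1)\le CN^{-12dk_1}$. Since $\sigma\ge t_1$ on $H_{2t_1}$ with probability tending to 1,
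$$\limsup_i\mathbb P(H_{2t_1})\le CN^{-11dk_1}.\tag{9.8}$$

**Step 5: from test points to all points.** There are at most $CN^{2dk_1}$ choices of $U$, $P$ and $P'$. Put $k_2=\lfloor k_1/3\rfloor$. By (9.8), Lemma 4.4 and (5.2), the following hold with probability tending to 1 as $i\to\infty$ and then $k_1\to\infty$:

- none of the events $H_{2t_1}$ occurs;
- every point of $\mathbf B$ is regular at a level in $[k_2,k_1]$ that is a multiple of $m$;
- (5.2) holds at level $k_2$ for both resolutions.

Let $u,v$ lie in one component of $E_U$. If this component has diameter at most $4N^{-k_2}$, then $\sigma'(u,v)\le N^{-k_2/2}$.

Otherwise, by Lemmas 3.2(a) and 4.2(b), a continuum of diameter at most $2N^{-k_2}$ joins $u$ to the core of a good cube in $U_{k_1}$. So $u$ is within $N^{-k_2/2}$ of a test point in both distances. The same holds for $v$.

It follows that $W^{\kappa-c_0}_{n,n'}\le2t_1+CN^{-k_2/2}$ on this event. Letting $k_1\to\infty$ shows that $\kappa-c_0$ is admissible. ∎
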